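\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\uni}{\mathbf{1}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
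\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CAlg}{\operatorname{CAlg}}
\newcommand{\Proof}{{\sl Proof.}\quad}
\newcommand{\QED}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Motivic rational homotopy types of curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rational homotopy type of a compact Riemann surface determines the genus and nothing more. For a smooth variety $X$ over a perfect field $k$, Iwanari \cite{I} lifted Sullivan's algebra of polynomial forms to a commutative algebra $M_X$ in the $\infty$-category $\DM(k)$ of motives with rational coefficients. This is the \emph{cohomological motivic algebra}, or motivic rational homotopy type, of $X$.

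If $X$ is a projective curve, the underlying motive of $M_X$ sees only the isogeny class of the Jacobian $J_X$. The basic question is how much more the multiplication sees. Dan-Cohen and Schlank \cite{DS} have suggested that $M_X$ should exhibit anabelian behaviour. The usual anabelian methods are not available here, since a rational homotopy type has no lattice and gives no access to finite covers.

We prove that in characteristic $p$ a non-isotrivial projective curve can be recovered from $M_X$. Frobenius induces an equivalence $M_{X^{(p)}}\simeq M_X$, so the most one can hope to recover is the perfection $X^{\perf}$.

\begin{Theorem}\label{motivic}
Let $X$ and $Y$ be smooth projective curves of genus at least $2$ over a perfect field $k$ of characteristic $p>0$.
\begin{enumerate}
\item Suppose that $X$ is not isotrivial. For every equivalence $M_Y\simeq M_X$ in $\CAlg(\DM(k))$ there is a unique $k$-isomorphism $X^{\perf}\simeq Y^{\perf}$ inducing the same map on $\ell$-adic $H^1$. In particular, $M_X\simeq M_Y$ if and only if $Y\simeq X^{(p^r)}$ for some $r\in\ZZ$.
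\item Suppose that $k$ is finite. Then the equivalences $M_Y\simeq M_X$ correspond bijectively to the quasi-isogenies $J_X\to J_Y$ which preserve the polarizations up to a rational factor.
\end{enumerate}
\end{Theorem}

The second part is easy, and shows that the hypothesis in the first is needed.

\vspace{2mm}
{\it Galois-theoretic form.}
The first part follows from a statement about a finite dimensional piece of one realization. Fix a prime $\ell\ne p$. Let $\pp_X$ be the Lie algebra of the $\QQ_\ell$-pro-unipotent geometric fundamental group of $X$, and let $\pp_X^{[n]}$ be its maximal $n$-step nilpotent quotient. If $X$ is defined over $K$, the absolute Galois group $G_K$ acts on it by outer automorphisms. Our main result is the following.

\begin{Theorem}\label{main}
For every $g\ge2$ there is an integer $n(g)$ with the following property. Let $K$ be a finitely generated field of characteristic $p>0$. Let $X$ and $Y$ be smooth projective curves of genus $g$ over $K$, not both isotrivial. For all $\ell\ne p$ and $n\ge n(g)$, the natural map
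\[
\Isom_{K^{\perf}}(X^{\perf},Y^{\perf})\longrightarrow
\Isom^{\mathrm{out}}_{G_K}(\pp_X^{[n]},\pp_Y^{[n]})
\]
to the set of $G_K$-equivariant outer isomorphisms of $\QQ_\ell$-Lie algebras is bijective.
\end{Theorem}

In characteristic zero, Grothendieck's anabelian conjecture for curves is due to Tamagawa \cite{Ta} and Mochizuki \cite{M}. Mochizuki proved it for pro-$p$ fundamental groups over sub-$p$-adic fields by $p$-adic Hodge theory. In characteristic $p$, Stix \cite{St} proved the analogue of Theorem~\ref{main} for the profinite fundamental group. Tsujimura \cite{Ts}, building on work of Sa\"\i di and Tamagawa over finite fields \cite{ST}, replaced it by its pro-$\Sigma$ quotient for a cofinite set of primes $\Sigma$.

Theorem~\ref{main} uses one prime, a nilpotent quotient of bounded class, and no integral structure. It may also be compared with the pointed Torelli theorem of Hain and Pulte \cite{H}, \cite{P}, whose proof needs the lattice in order to apply the classical Torelli theorem. We use none of these results. The proof has a local part and a global part.

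\vspace{2mm}
{\it Reduction graphs.}
In Section~\ref{local} we show that, at each place of a global function field, the outer Galois action on $\pp_X^{[n]}$ determines the metrized reduction graph up to scale.

The description of the monodromy goes back to Asada, Matsumoto and Oda \cite{AMO}. Betts and Dogra \cite{BD} expressed the unipotent Kummer map by harmonic analysis on the graph and proved that it is injective on the graph. They recovered the graph from the fundamental \emph{groupoid}, whose objects are the points of the curve. Cheng and Katz \cite{CK} proved an integral Torelli theorem for pointed bridgeless graphs.

We follow the viewpoint of \cite{BD}, but we are given neither the points nor a lattice. We locate the graph inside the local Selmer scheme by showing that its periods are intrinsic.

\vspace{2mm}
{\it The transported diagonal.}
An isomorphism of Lie algebras carries the diagonal of $Y\times Y$ to a divisor class $D$ on $X\times Y$. The problem is to show that $D$ is represented by a curve. In Section~\ref{transport} we extend $D$ to a projective threefold, and the local result guarantees that it still intersects like a diagonal.

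In Section~\ref{index} we build from $D$ a nef and big class $L$ with $L\cdot D\equiv0$. For $X=Y$ it is the class $\psi_1+\psi_2$ from $\overline{\mathcal{M}}_{g,2}$. By the equality case of the Hodge index theorem, due to Luo \cite{Lu}, $D$ is then a combination of divisors on which $L$ is trivial. One of them is the graph of the required isomorphism. The computations on triple products are in the spirit of Gross--Schoen \cite{GS} and Zhang \cite{Z}.

\vspace{2mm}
{\it Formality.}
Section~\ref{algebras} returns to motives. Iwanari asks in \cite[Section 6.3]{I} whether the motivic algebra of a once-punctured curve is a trivial square zero extension of the unit. For non-isotrivial curves of genus at least $2$ in characteristic $p$, the answer is no (Corollary~\ref{nonformal}).

\vspace{2mm}
The integer $n(g)$ comes from a compactness argument, and we do not estimate it. We treat isomorphisms only. In Theorem~\ref{motivic}~(1) we make no claim about self-equivalences of $M_X$ that are trivial on cohomology.

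\section{Notation and Convention}

\subsection{}
Curves are geometrically connected. A curve is \emph{isotrivial} if over an algebraic closure of the base field it is defined over $\overline{\FF}_p$. Over a perfect field, an isomorphism between the perfections of two smooth projective curves is a power $X\to X^{(p^r)}$ of Frobenius, $r\in\ZZ$, followed by an isomorphism.

\subsection{}\label{surface}
Lie algebras are pro-nilpotent and linear forms are continuous. Let $X$ be projective of genus $g\ge2$. Put $V=\pp_X^{\mathrm{ab}}$, and let $\theta\in\wedge^2V$ be the fundamental class. It is dual to a symplectic form $\langle\ ,\ \rangle$. We trivialize Tate twists once and for all. We use the following standard facts (cf.\ \cite{La}).
\begin{itemize}
\item $\pp_X$ is isomorphic to the completion of $\operatorname{Lie}(V)/(\theta)$. Its cohomology is that of the curve, and $H^i$ has weight $i$ for this grading.
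\item The centre of $\pp_X^{[n+1]}$ is the kernel of $\pp_X^{[n+1]}\to\pp_X^{[n]}$.
\item The kernel of a non-zero character of $\pp_X$ is free, and so is every closed subalgebra of it.
\end{itemize}
An isomorphism $\phi:\pp_X^{[n]}\to\pp_Y^{[n]}$ with $n\ge2$ satisfies $\phi(\theta_X)=c\,\theta_Y$ for a scalar $c\neq0$, its \emph{multiplier}. Equivalently, $\langle\phi a,\phi b\rangle=c\langle a,b\rangle$. Frobenius has multiplier $p$.

\subsection{}\label{tools}
We use two theorems on families. If $K$ is finitely generated of characteristic $p$, then $\Hom(J_X,J_Y)\otimes\QQ_\ell=\Hom_{G_K}(V_X,V_Y)$ (Zarhin and Mori, see \cite[XII]{MB}). The relative dualizing sheaf of a non-isotrivial semistable family of curves of genus at least $2$ over a projective curve, with smooth generic fibre, is nef and has positive square (Szpiro \cite{Sz}).

Numerical equivalence is denoted by $\equiv$.

\section{Monodromy and reduction graphs}\label{local}

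Let $E$ be a field of characteristic zero and $\Lambda\subset E$ a subfield with an ordering. The main example is $\QQ\subset\QQ_\ell$. The general case is needed for Corollary~\ref{finitelevel}.

\subsection{}
A \emph{stable graph} is a finite connected graph $\Gamma$ with edge lengths $l(e)\in\Lambda_{>0}$ and vertex genera $g_v\ge0$ such that $2g_v-2+n_v>0$, where $n_v$ is the valence. Its genus is $g=b_1(\Gamma)+\sum g_v\ge2$. We write $t$ for arc length on an edge. For a function $q$ on $\Gamma$ which is polynomial on each closed edge, put
\[
\nabla^2q=-q''dt-\sum_v(\text{sum of the outgoing slopes of $q$ at $v$})\,\delta_v.
\]
Then Green's formula $\int q\,\nabla^2q=\int(q')^2dt$ holds.

For each vertex $v$ let $H_v$ be a symplectic $E$-vector space of dimension $2g_v$, with fundamental class $\theta_v$. Consider the Lie algebra generated by $H_v$ and by symbols $x_e$ for the oriented edges leaving $v$, subject to
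\begin{equation}\label{vertex}
\theta_v+\sum_e x_e=0.
\end{equation}
Identifying $x_e$ with $-x_{\bar e}$ along each edge gives a graph of pro-unipotent groups. Let $\pp=\pp(\Gamma)$ be the Lie algebra of its pro-unipotent fundamental group at a base vertex. It has a grading $\pp=\prod_{m\ge0}\pp_m$, in which paths in $\Gamma$ have degree $0$, the $H_v$ have degree $1$, and the $x_e$ have degree $2$. The group $P_0=\exp\pp_0$ is the Malcev completion of $\pi_1(\Gamma)$.

The abelianization is $V=V_0\oplus V_1\oplus V_2$, with $V_0=H_1(\Gamma,E)$ and $V_1=\bigoplus H_v$. Summing \eqref{vertex} over a spanning tree $T$ gives a presentation of $\pp$ with one relation, whose leading term is
\begin{equation}\label{theta}
\theta=\sum_v\theta_v+\sum_{e\notin T}\gamma^{(e)}\wedge x_e.
\end{equation}
Here $\gamma^{(e)}$ is the cycle determined by $e$ and $T$. So $\pp$ has the properties listed in Section~\ref{surface}. For $\gamma\in V_0$, the number $\langle\gamma,x_e\rangle$ is the coefficient $\gamma_e$ of $e$ in $\gamma$.

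A vertex $\tilde v$ and an oriented edge $\tilde e$ of the universal cover $\widetilde\Gamma$ determine a subspace $H_{\tilde v}\subset\pp_1$ and an element $x_{\tilde e}\in\pp_2$. These generate the ideal $\nn=\pp_{>0}$. Let $s:\widetilde\Gamma\to\pp_2$ be the function which vanishes at the base vertex and has derivative $x_{\tilde e}$ along $\tilde e$. The \emph{monodromy} is the derivation $N$ of degree $2$ for which the elements $\nu(t)=N+s(t)$ of $\pp\rtimes EN$ satisfy
\begin{equation}\label{commute}
\gamma\nu(t)\gamma^{-1}=\nu(\gamma t),\qquad
[\nu(t),x_{\tilde e}]=0\ \ (t\in\tilde e),\qquad
[\nu(\tilde v),H_{\tilde v}]=0
\end{equation}
for $\gamma\in\pi_1(\Gamma)$. It is the logarithm of the product of the Dehn twists along the edges, raised to the powers $l(e)$.

An isomorphism $\phi:\pp(\Gamma)\to\pp(\Gamma')$, or one between their $n$-step quotients, is \emph{compatible} if it is graded and $\phi N\phi^{-1}\in N'+\ad\pp(\Gamma')_2$.

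\begin{Proposition}\label{geometric}
Let $X$ and $Y$ be projective curves of genus $g\ge2$ with split stable reduction over a local field of characteristic $p$. Let $\Gamma_X$ and $\Gamma_Y$ be their dual graphs, metrized by the thickness of the nodes. There are identifications $\pp_X=\pp(\Gamma_X)$ and $\pp_Y=\pp(\Gamma_Y)$ under which every Galois equivariant outer isomorphism of $n$-step quotients has a compatible representative.
\end{Proposition}

\Proof
The geometric pro-$\ell$ fundamental group is that of a graph of groups over $\Gamma_X$, whose vertex groups are the fundamental groups of the components with the nodes removed. Inertia acts through the above product of Dehn twists. See \cite{AMO}, \cite{BD}; this description depends only on the logarithmic special fibre.

A lift of Frobenius acts with negative weights on the unipotent fundamental group of each punctured component. Hence any two of its tangential base points are joined by a unique invariant path. Using these paths and grading by the opposite of the weight, we obtain $\pp_X=\pp(\Gamma_X)$.

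If $\phi$ is equivariant, the two weight cocharacters have the same image in the group of outer automorphisms. Inner automorphisms form a unipotent group, so the two cocharacters are conjugate by one of them. We may thus assume that $\phi$ is graded. Then $\phi N\phi^{-1}-N'$ is an inner derivation of degree $2$.
\QED

The main result of this section is the following.

\begin{Theorem}\label{graph}
Let $\phi:\pp(\Gamma)\to\pp(\Gamma')$ be a compatible isomorphism with multiplier $c$. There is an isomorphism of graphs $\tau:\Gamma\to\Gamma'$ such that $l(\tau e)=c\,l(e)$ for every edge, $\phi=\tau_*$ on $V_0$, and $\phi(H_v)=H_{\tau v}$ in $V_1$ for every vertex.
\end{Theorem}

\subsection{}
Identify $\pp(\Gamma)\rtimes EN$ with $\pp(\Gamma')\rtimes EN'$ by means of $\phi$. The two graphs then share the affine space $\cA=N+\pp_2$ and the conjugation action of $P_0$ on it. Let $\cR$ be the ring of $P_0$-invariant polynomial functions on $\cA$. By \eqref{commute}, an element $f\in\cR$ gives functions $f\circ\nu$ on $\Gamma$ and $f\circ\nu'$ on $\Gamma'$. We denote both by $f$.

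The first lemma is the key point.

\begin{Lemma}\label{primitive}
To $f\in\cR$ and $\omega\in V_2^\vee$ one can attach, bilinearly, a polynomial function $h$ on $\cA$ and an element $\chi\in V_0^\vee$ such that, for all $\xi\in\cA$:
\begin{enumerate}
\item $h(\gamma\xi\gamma^{-1})=h(\xi)+\chi(\gamma)$ for $\gamma\in P_0$;
\item $\frac{d}{dt}h(\xi+tx)=\omega(x)f(\xi+tx)$ for every $x\in\pp_2$ with $[\xi,x]=0$.
\end{enumerate}
Consequently, for $\gamma\in V_0$,
\begin{equation}\label{period}
\sum_{e\subset\Gamma}\gamma_e\,\omega(x_e)\int_ef\,dt
=\chi(\gamma)=
\sum_{e'\subset\Gamma'}\gamma_{e'}\,\omega(x_{e'})\int_{e'}f\,dt'.
\end{equation}
\end{Lemma}

\Proof
We may assume $V_2\ne0$. Then $V_0\ne0$, so $\nn$ is free, on generators of degrees $1$ and $2$. Let $U$ be its completed enveloping algebra and $I$ the augmentation ideal. The space $Ue^N$ is dual to the coordinate ring of the coset $\exp(\nn)e^N$, and $P_0$ acts on it by conjugation.

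The right $U$-module $I$ is topologically free on the generators of $\nn$, and $\omega$ kills $\pp_1$ and $[\pp_1,\pp_1]$. Hence there is a unique continuous linear map
\[
\partial:Ie^N\to Ue^N,\qquad
\partial(yu)=\omega(y)u\quad(y\in\pp_1\oplus\pp_2,\ u\in Ue^N).
\]
By uniqueness it commutes with $P_0$.

Extend $f$ to an invariant function on the coset by applying it to the degree $2$ part of the logarithm. This is an invariant linear form $\lambda$ on $Ue^N$ with $\lambda(e^\xi)=f(\xi)$. Put
\[
h(\xi)=\lambda\bigl(\partial(e^\xi-e^N)\bigr).
\]
The difference $h(\xi)-h(\xi')=\lambda\partial(e^\xi-e^{\xi'})$ is invariant under simultaneous conjugation. So $h(\gamma\xi\gamma^{-1})-h(\xi)$ is independent of $\xi$, and it is then an additive character of $P_0$. This proves (1).

If $[\xi,x]=0$, then $\frac{d}{dt}e^{\xi+tx}=xe^{\xi+tx}$, which proves (2). Integrating (2) along the lift of a loop in either graph gives \eqref{period}.
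\QED

The next lemma produces enough elements of $\cR$. The functions are those of the depth two Kummer map in \cite{BD}. For $\alpha\in V_1^\vee$, let $\alpha_v$ be its component in $H_v^\vee$, where $v$ is a vertex of either graph.

\begin{Lemma}\label{potential}
Let $\alpha,\alpha'\in V_1^\vee$, $\omega_i\in V_2^\vee$ and $a_i\in E$. Define a measure on $\Gamma$ by
\[
\mu=\sum_v(\alpha\wedge\alpha')(\theta_v)\,\delta_v+\sum_e\sum_ia_i\,\omega_i(x_e)^2dt|_e,
\]
and a measure $\mu'$ on $\Gamma'$ by the same formula. Suppose that one of them has total mass zero. Then there is $q\in\cR$ with $\nabla^2q=\mu$ on $\Gamma$, $\nabla^2q=\mu'$ on $\Gamma'$, and
\begin{equation}\label{eigen}
\sum_{v\in\Gamma}q(v)\,\alpha_v=\sum_{w\in\Gamma'}q(w)\,\alpha_w.
\end{equation}
\end{Lemma}

\Proof
For $\omega\in V_2^\vee$, conjugation by $\gamma\in P_0$ adds to the function $\xi\mapsto\omega(\xi-N)$ the constant $\eta_\omega(\gamma)=\sum_el(e)\gamma_e\omega(x_e)$. Since the lengths are positive, $\omega\mapsto\eta_\omega$ is an isomorphism $V_2^\vee\to V_0^\vee$. Put
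\[
u_i(\xi)=\omega_i(\xi-N),\qquad
\beta=\alpha\wedge\alpha'+\sum_ia_i\,\eta_{\omega_i}\wedge\omega_i.
\]
By \eqref{theta}, the masses of $\mu$ and $\mu'$ are $\beta(\theta)$ and $\beta(\theta')$. So both vanish, and there is a linear form $b$ on $\pp$, of degree $2$, with $b([y,y'])=\beta(y,y')$. Set
\[
q(\xi)=b(\xi-N)-\tfrac12\sum_ia_i\,u_i(\xi)^2.
\]
For $x\in\pp_2$ we have $b(\gamma x\gamma^{-1})=b(x)+\sum a_i\eta_{\omega_i}(\gamma)\omega_i(x)$. Hence the one-form $dq$ is invariant, and $P_0$ changes $q$ by a character. After adding an element of $V_2^\vee$ to $b$, we have $q\in\cR$.

On an edge $e$ of either graph, $q''=-\sum a_i\omega_i(x_e)^2$. By \eqref{vertex}, the outgoing slopes at $v$ add up to $-b(\theta_v)$. This gives the two Laplacians.

The Lie algebra $\nn$ is either free or has a single relation, of degree $2$. So $\pp_3$ is the quotient of $\pp_1\widehat\otimes\pp_2$ by the Jacobi identity, and we can define
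\[
m:\pp_3\to E,\quad[y,x]\mapsto\alpha(y)b(x),
\qquad
\rho_i:\pp_3\to\pp_1,\quad[y,x]\mapsto\omega_i(x)y.
\]
The first map is well defined because $\alpha\wedge\alpha\wedge\alpha'=0$. Put $T_i=\rho_i\circ\ad N$ and
\[
\sigma=m\circ\ad N-\tfrac12\sum_ia_i\,\alpha\circ T_i^2\ \in\pp_1^\vee.
\]
Suppose that $y\in\pp_1$ commutes with $\xi\in\cA$. Then $[N,y]=[y,\xi-N]$, so $T_iy=u_i(\xi)y$ and $\sigma(y)=q(\xi)\alpha(y)$. For either graph, the $H_{\tilde v}$ span a dense subspace of $\pp_1$. By \eqref{commute}, both sides of \eqref{eigen} are therefore equal to $\sigma$.
\QED

A \emph{source} of $\Gamma$ is a circuit (a simple cycle) or a vertex of positive genus. A source $A$ carries a probability measure $\mu_A$, namely normalized arc length or the Dirac mass. For distinct sources $A$ and $A'$, Lemma~\ref{potential} gives $q_{AA'}\in\cR$ with
\[
\nabla^2q_{AA'}=\mu_A-\mu_{A'}\quad\text{on }\Gamma.
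\]
For a circuit $A$ one uses $\omega=\langle A,\cdot\rangle$. For a vertex one prescribes the components of $\alpha$ and $\alpha'$ there, and that component of $\alpha$ is non-zero.

We shall use the following consequence of stability. A connected subgraph, left after deleting at most two edges that join it to the rest of $\Gamma$, contains a source.

\subsection{}
For a non-separating edge $e$ of either graph, let $\qq_e$ be the kernel of the restriction map $\cR\to E[t]$. Part (4) of the next lemma is a form of the injectivity theorem of \cite{BD}.

\begin{Lemma}\label{separate}
The following hold in each of the two graphs.
\begin{enumerate}
\item $\cR/\qq_e$ contains a non-zero ideal of $E[t]$.
\item For $\omega\in V_2^\vee$, the differential $\omega(x_e)dt$ on the fraction field of $\cR/\qq_e$ depends only on $\omega$ and on the ideal $\qq_e\subset\cR$.
\item Distinct non-separating edges have distinct ideals.
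\item $\cR$ separates the vertices.
\end{enumerate}
\end{Lemma}

Before the proof we record how (1) is used. Finitely many distinct primes of the form $\qq_e$ have one dimensional quotients, so none contains another. Hence the elements of $\cR$ lying in all of them but $\qq_e$ restrict on $e$ to a set containing a non-zero ideal $J\subset E[t]$. Moreover, by the Chinese remainder theorem:
\begin{itemize}
\item[$(*)$] a polynomial $G$ with $G'\in J$ can take arbitrary values at finitely many given points.
\end{itemize}

\Proof
Choose a circuit $A$ through $e$ and, using $g\ge2$, a source $A'$ not containing $e$. Then $q=q_{AA'}$ has degree exactly $2$ on $e$. So $\cR/\qq_e$ is infinite dimensional, and $E[t]$ is finite over it.

Given $\omega$, we can therefore choose $f\notin\qq_e$ for which $\chi=0$ in Lemma~\ref{primitive}. Then $h\in\cR$ and $\omega(x_e)dt=dh/f$. This proves (2). It also shows that the fraction field of $\cR/\qq_e$ contains $dq/dt$, hence equals $E(t)$. Taking the conductor proves (1).

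Suppose that $\qq_e=\qq_{e_1}$ for distinct edges $e$ and $e_1$. By (2), they lie on the same circuits, so deleting both disconnects the graph. Orient them along a circuit. Then $x_e=x_{e_1}$ in $V$, so $dt=dt_1$ by (2). Choose sources $A$ and $A'$ on the two sides. The function $q_{AA'}$ is affine on $e$ and on $e_1$. Its two slopes differ by $\pm1$, since the total flux through the cut is $1$. This contradicts $dt=dt_1$ and proves (3).

Suppose that $\cR$ does not separate two vertices $v\ne v'$, and let $\pi$ be a path from $v$ to $v'$. The linear form $f\otimes\omega\mapsto\int_\pi f\omega(x_e)dt$ vanishes wherever $\chi$ does, because then $h\in\cR$. So it equals $\chi(\gamma)$ for some $\gamma\in V_0$. By \eqref{period}, (3) and $(*)$, the chain $\pi-\gamma$ contains no non-separating edge. Hence $v$ and $v'$ are joined by a path of bridges. If $A$ and $A'$ are sources beyond its two ends, $q_{AA'}$ has constant slope $\pm1$ along it. This function separates $v$ from $v'$, a contradiction.
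\QED

{\it Proof of Theorem~\ref{graph}.}
We first match the non-separating edges. Let $\Gamma^\circ$ be their union, and let $e$ be one of them. Choose $\gamma$ and $\omega$ with $\gamma_e\omega(x_e)\ne0$. By \eqref{period} and $(*)$, there is a non-separating edge $e'$ of $\Gamma'$ with $\qq_{e'}=\qq_e$. By symmetry and Lemma~\ref{separate}~(3), the map $e\mapsto e'$ is a bijection.

The rings $E[t]$ and $E[t']$ are both the normalization of $\cR/\qq_e$, and $\omega(x_e)dt=\omega(x_{e'})dt'$ for all $\omega$. So \eqref{period} gives
\[
\gamma_e\int_edG=\gamma_{e'}\int_{e'}dG\qquad(\gamma\in V_0,\ G'\in J).
\]
By $(*)$, the two edges have the same endpoints on the line $\Spec E[t]$. Orient them accordingly. Then $\gamma_e=\gamma_{e'}$ for all $\gamma$, and $l(e)x_e=l(e')x_{e'}$ in $V$. The first equality says that $x_e=c\,x_{e'}$ in $V$, so $l(e')=c\,l(e)$.

By Lemma~\ref{separate}~(4), the edge bijection respects incidence. We obtain an isomorphism $\tau:\Gamma^\circ\to\Gamma'^\circ$. It multiplies lengths by $c$, induces $\phi$ on $V_0$, and satisfies $f\circ\tau=f$ for $f\in\cR$.

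Next we match the vertices of positive genus. Let $\alpha\in H_v^\vee$ for a vertex $v$ of $\Gamma$. Suppose that $\alpha$ has non-zero components at two vertices $w\ne w'$ of $\Gamma'$. Choose $\alpha'$ so that $\mu'=\delta_w-\delta_{w'}$ in Lemma~\ref{potential}, with all $a_i=0$. Then \eqref{eigen} gives $q(w)=q(v)=q(w')$. But the slopes of $q$ on $\Gamma'$ lie in $\Lambda$, so $q(w)-q(w')>0$ by Green's formula. This is a contradiction.

So $H_v^\vee$ lies in a single $H_w^\vee$, and by symmetry they are equal. Put $\tau v=w$. Then $\theta_v=c\,\theta_{\tau v}$. Moreover, \eqref{eigen} now says that $q(v)=q(\tau v)$ whenever $\alpha_v\ne0$.

It remains to match the bridges. Call a connected component of $\Gamma^\circ$, or a vertex of positive genus, a \emph{piece}. A vertex lying on $\Gamma^\circ$ counts as a piece of its own if its genus is positive. Let $B\ne B'$ be pieces, and let $d(B,B')$ be the total length of the bridges separating them. Choose sources $A\subset B$ and $A'\subset B'$, and put $q=q_{AA'}$. Green's formula reads
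\[
\int q\,(\mu_A-\mu_{A'})=\int_{\Gamma^\circ}(q')^2dt+d(B,B').
\]
On $\Gamma'$ we have $\nabla^2q=c^{-1}(\mu_{\tau A}-\mu_{\tau A'})$. By what we have proved, Green's formula there becomes
\[
c^{-1}\!\int q\,(\mu_A-\mu_{A'})=c^{-1}\!\int_{\Gamma^\circ}(q')^2dt+c^{-2}d(\tau B,\tau B').
\]
Hence $d(\tau B,\tau B')=c\,d(B,B')$.

Collapse each component of $\Gamma^\circ$ to a point. The result is a metric tree in which, by stability, every vertex of valence at most $2$ is the image of a piece. Such a tree is determined by the distances between the pieces. So the two trees are similar, with ratio $c$.

Finally, let $B$ be a component of $\Gamma^\circ$. The Laplacian of $q|_B$, computed in $B$, is $\mu_A-\delta_b$, where $b$ is the vertex of $B$ nearest to $B'$. So $\tau$ respects the points at which bridges and vertices of positive genus are attached. Therefore $\tau$ extends to $\Gamma$.
\QED

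\begin{Corollary}\label{finitelevel}
For every $g\ge2$ there is $n(g)\ge5$ with the following property. For every field $E$ of characteristic zero and all stable graphs of genus $g$ with rational lengths, the conclusion of Theorem~\ref{graph} holds for every compatible isomorphism of the $n(g)$-step quotients.
\end{Corollary}

\Proof
Otherwise there are counterexamples $\phi_n$ of arbitrarily large level $n$, over fields $E_n$. There are finitely many combinatorial types, so we may assume that only the lengths vary with $n$.

Take an ultraproduct along a non-principal ultrafilter. We get a field $E$ and two graphs with lengths in the ordered field $\Lambda={}^*\QQ\subset E$. For each fixed $m$, the $m$-step quotients are finite dimensional and $N$ is linear in the lengths. So the $\phi_n$ define a compatible isomorphism at every level $m$, and hence one of the full Lie algebras.

Theorem~\ref{graph} applies to it. Its conclusion is a finite system of equations in the lengths, $c$ and $\phi|_V$. It therefore holds for some of the $\phi_n$, a contradiction.
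\QED

\section{The transported diagonal}\label{transport}

\subsection{}\label{setting}
In this section and in Sections~\ref{nefsection}--\ref{globalfield}, $K$ is a function field in one variable over a finite field. Let $X$ and $Y$ be projective curves of genus $g\ge2$ over $K$. Let $\phi:\pp_X^{[n]}\to\pp_Y^{[n]}$ be an equivariant outer isomorphism with multiplier $c$, where $n\ge n(g)$.

After a finite extension of $K$, both curves have split stable reduction everywhere, with all thicknesses divisible by $3$. At each place, Proposition~\ref{geometric} and Corollary~\ref{finitelevel} give an isomorphism $\tau:\Gamma_X\to\Gamma_Y$. In particular $c\in\QQ_{>0}$ if there is a singular fibre.

Extend the constants to $\overline{\FF}_p$, and let $S$ be the corresponding smooth projective curve. Cut every edge into three equal parts, and let $\cX$ and $\cY$ be the resulting semistable models over $S$. Their dual graphs have no loops or multiple edges. We write $X_v$ and $Y_w$ for the components of the fibres, and $\omega_X$ and $\omega_Y$ for the relative dualizing sheaves. A superscript $\circ$ denotes restriction to a fixed affine open $S^\circ\subset S$ over which both models are smooth.

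Fix an isomorphism $\overline{\QQ}_\ell\simeq\CC$. Cohomology and divisor classes have coefficients in $\CC$. A bar over a divisor class denotes conjugation of its coefficients. By Section~\ref{tools}, $\phi$ induces an element $\varphi\in\Hom(J_X,J_Y)\otimes\CC$, and $\varphi^\dagger\varphi=c$, where $\dagger$ is the transpose with respect to the polarizations.

Products are taken over $S$. Subscripts such as $12$ indicate pullback from the corresponding factors, and $\Delta$ denotes a diagonal.

\begin{Proposition}\label{open}
There is a class $D\in\Pic(\cX^\circ\times\cY^\circ)\otimes\CC$ which has degree $1$ on $\{x\}\times Y$, has degree $c$ on $X\times\{y\}$, induces $\varphi$, and satisfies
\[
D_{12}\cdot(\Delta_{23}-D_{13})=0\quad\text{in }H^4(\cX^\circ\times\cY^\circ\times\cY^\circ).
\]
\end{Proposition}

\Proof
Let $\mathcal{V}$ be a product of copies of $\cX^\circ$ and $\cY^\circ$. Its cohomology is the continuous cohomology of a group $\Pi$, which is an extension of $\pi=\pi_1(S^\circ)$ by the pro-$\ell$ fundamental group $\Pi_0$ of the fibre.

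Let $C_m^r$ be the space of continuous functions on $\Pi^r$ killed by the $(m+1)$-st power of the augmentation ideal of $\Pi_0^r$. These spaces form a subcomplex $C_m^\bullet$ of the cochain complex, and $C_m^\bullet\cdot C_{m'}^\bullet\subset C_{m+m'}^\bullet$. For the fibre, the analogous subcomplex consists of the polynomial cochains of weight at most $m$ on the Malcev completion. By Section~\ref{surface}, its cohomology is the cohomology of the fibre in degrees at most $m$. The Hochschild--Serre spectral sequence then gives $H^i(C_m^\bullet)=H^i(\mathcal{V})$ for $i\le m$.

For $m\le4$, the complex $C_m^\bullet$ depends only on the pushout of $\Pi$ to the $4$-step quotient of the Malcev completion. For $\mathcal{V}=\cX^\circ$ this pushout is
\[
\pi\times_{\Out(\pp_X^{[5]})}\Aut(\pp_X^{[5]}),
\]
by the description of the centre in Section~\ref{surface}. In general it is a fibre product of such groups over $\pi$. Thus $\phi$ allows us to replace any factor $\cY^\circ$ by $\cX^\circ$ in $H^2$ and $H^4$. This transport is compatible with cup products, projections, diagonals and restriction to fibres.

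Transport $\Delta\in H^2(\cY^\circ\times\cY^\circ)$ in the first factor and in both factors. We obtain classes $\delta\in H^2(\cX^\circ\times\cY^\circ)$ and $\delta'\in H^2(\cX^\circ\times\cX^\circ)$. The identity $\Delta_{12}(\Delta_{23}-\Delta_{13})=0$ becomes $\delta_{12}(\Delta_{23}-\delta_{13})=0$. It remains to show that $\delta$ is algebraic.

A diagonal satisfies $\Delta_{13}(\zeta_{12}-\zeta_{32})=0$ for every class $\zeta$ of degree $2$. Hence so does $\delta'$. On the triple product of $\cX^\circ$ we get
\[
\Delta_{12}\delta'_{23}=\Delta_{12}\delta'_{13}=\delta'_{13}\Delta_{23}.
\]
Integrating over the first factor gives $\delta'=c\Delta$. Restricting to the diagonal, we see that the transport carries $\omega_Y$ to $c\,\omega_X$. It follows that $\delta\cdot\omega_Y=c\,\delta\cdot\omega_X$, and therefore
\[
\pr_{1*}(\delta\cdot\omega_Y)=c\,\omega_X,\qquad\pr_{2*}(\delta\cdot\omega_X)=\omega_Y.
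\]

Since $\varphi$ is algebraic, there is a divisor class $D'$ which agrees with $\delta$ on the fibres. As $S^\circ$ is affine, the Leray spectral sequence gives $\delta-D'=\pr_1^*a+\pr_2^*b$. Since $H^2(S^\circ)=0$, we have $(2g-2)a=\pr_{1*}((\delta-D')\omega_Y)$. So $a$ is algebraic, and likewise $b$.
\QED

\subsection{}
At each singular fibre, order the vertices of $\Gamma_X$ and transfer the order to $\Gamma_Y$ by $\tau$. Orient each edge towards its larger vertex. Give the products of these graphs the standard triangulation of a product of ordered simplicial complexes. Thus a square $e\times e'$ is cut along the diagonal which starts at the pair of initial vertices.

As in \cite{GS}, these triangulations define projective toroidal modifications
\[
\cZ\to\cX\times\cY,\qquad\cZ_Y\to\cY\times\cY,\qquad\cW\to\cX\times\cY\times\cY.
\]
They have no exceptional divisors. Their singularities are simplicial toric, so they are $\QQ$-factorial and rationally smooth. The projections extend to morphisms $\pr_{12},\pr_{13}:\cW\to\cZ$ and $\pr_{23}:\cW\to\cZ_Y$.

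The component $Z_{vw}$ of a fibre of $\cZ$ is a weighted blow-up of $X_v\times Y_w$. It contains an exceptional curve $C_{ee'}$ for each square whose diagonal ends at $(v,w)$.

Suppose that $w=\tau v$ and that $e$ is an edge at $v$. Let $a_e\in X_v$ and $b_e\in Y_w$ be the nodes corresponding to $e$ and $\tau e$. Let $\Xi_e$ be the part of the pullback of $X_v\times\{b_e\}$ supported on $C_{e,\tau e}$. Because $l(\tau e)=c\,l(e)$, the corresponding part of the pullback of $\{a_e\}\times Y_w$ is $c^{-1}\Xi_e$. The strict transforms of these two curves are disjoint, so
\begin{equation}\label{Xi}
\Xi_e^2=-c.
\end{equation}
By Theorem~\ref{graph}, $\varphi$ induces $\varphi_v\in\Hom(J_{X_v},J_{Y_w})\otimes\CC$ with $\varphi_v^\dagger\varphi_v=c$. Let $D_v$ be the numerical class on $X_v\times Y_w$ which induces $\varphi_v$ and has degrees $1$ and $c$ on $\{x\}\times Y_w$ and $X_v\times\{y\}$ respectively.

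A point of $X$ reducing to $t\in\Gamma_X$ cuts out of $\cZ$, after normalization, a semistable model of $Y$. For a class $D$ on $\cZ$, let $D(t)$ be its multidegree on this model. It is a divisor on $\Gamma_Y$.

\begin{Proposition}\label{extend}
The class $D$ extends to $\cZ$ in such a way that, in every fibre, $D(t)=[\tau t]$ and
\begin{equation}\label{restriction}
D|_{Z_{vw}}\equiv0\quad(w\ne\tau v),\qquad
D|_{Z_{v,\tau v}}\equiv D_v-\sum_e\Xi_e.
\end{equation}
\end{Proposition}

\Proof
Take any extension. Write $e_\lambda$ for the point at fraction $\lambda$ of an edge $e$. The toric description of $\cZ$ shows that
\[
D(e_\lambda)=\sum_wm(e,w)[w]+\sum_{e'}\kappa(e,e')[e'_\lambda]\qquad(0\le\lambda\le1),
\]
with coefficients independent of $\lambda$. Near $C_{ee'}$ the class $D$ is given by a piecewise affine function on $e\times e'$. Up to a fixed sign, $\kappa(e,e')$ is the jump of its slope in the second variable across the diagonal. The jump in the first variable is $\kappa(e,e')\,l(e')/l(e)$, and this is the corresponding coefficient for slices in the other direction.

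For fixed $v$, the multidegrees $Z_{vw}(v)$ span the divisors of degree zero on the vertices of $\Gamma_Y$. After adding vertical divisors, we may therefore assume that $D(v)=[\tau v]$ for every vertex $v$. Then the chain $\kappa(e)=\sum_{e'}\kappa(e,e')e'$ has the same boundary as $\tau e$.

Let $\varpi$ denote orthogonal projection from chains to cycles, for the edge length pairing. The retraction of a Jacobian onto its skeleton is functorial. By \cite[Theorem 1.3]{BR}, it turns the Abel--Jacobi map into the tropical Abel--Jacobi map. So, for an integral class $D$, the class of $D(t)$ in the tropical Picard group is, up to translation, the image of $t$ under the induced map of tropical Jacobians. Comparing increments along $e$ gives
\[
\varpi(\kappa(e))=\varphi(\varpi(e)).
\]
This identity is linear in $D$, so it holds for our class. Since $\varphi=\tau_*$ on cycles and $\tau$ is a similarity, the right side is $\varpi(\tau e)$. Thus $\kappa(e)-\tau e$ is a cycle with zero projection. Hence $\kappa(e)=\tau e$ and $D(t)=[\tau t]$.

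Now consider the multidegree on $\Gamma_X$ of the slice over a vertex $w$ of $\Gamma_Y$. As $w$ crosses the edge $\tau e$, it changes by $c$ times the boundary of $e$. So it differs from $c[\tau^{-1}w]$ by a divisor of degree zero which is independent of $w$. We remove this difference by adding a vertical divisor pulled back from $\cX$. This does not change $D(t)$.

The two sides of \eqref{restriction} now have the same degrees on both rulings and, by \eqref{Xi}, on all exceptional curves. They also induce the same map $J_{X_v}\to J_{Y_w}$, namely the component of $\varphi$ on the abelian parts of the special fibres. This proves \eqref{restriction}.
\QED

The closure of the diagonal in $\cZ_Y$ has the same description, with $\tau$ and $\varphi$ equal to the identity. By \eqref{Xi}, $D$ has degree zero on the strict transforms of $\{a_e\}\times Y_w$ and $X_v\times\{b_e\}$. So among the curves of $Z_{v,\tau v}$ lying over a node of either factor, only the $C_{e,\tau e}$ have non-zero degree.

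\subsection{}
On $\cW$ put $u=\Delta_{23}-D_{13}$ and $z=D_{12}\cdot u$.

\begin{Proposition}\label{null}
The classes $z$ and $\bar z$ vanish in the cohomology of every component of every fibre of $\cW\to S$, and $z\cdot\bar z=0$.
\end{Proposition}

\Proof
Consider the component over $X_v\times Y_w\times Y_{w'}$. If $w\ne\tau v$, then $D_{12}$ vanishes on it. If $w=\tau v\ne w'$, then $u$ vanishes on it. So assume $w=w'=\tau v$, and pass to a toroidal resolution of the component. Its $H^2$ is spanned by the exceptional divisors and by $H^2(X_v\times Y_w\times Y_w)$. By Poincar\'e duality, it suffices to pair $z$ with these classes.

A class pulled back from the first two factors pairs to zero, because $u$ has degree zero on the third factor. The class of a general point $y$ of the third factor gives
\[
D\cdot\bigl(X_v\times\{y\}-c\,\{x\}\times Y_w\bigr)=c-c=0.
\]
Let $\zeta\in H^1(X_v\times Y_w)$, and let $\eta$ be in $H^1$ of the third factor. The exceptional classes do not contribute to the pairing with $\zeta\otimes\eta$. Up to sign, this pairing is
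\[
D_v\cdot\zeta\cdot(\pr_2^*\eta-\pr_1^*\varphi_v^*\eta).
\]
It vanishes, since $D_v$ is the image of the diagonal of $Y_w$ under the ring isomorphism $H^*(Y_w)\to H^*(X_v)$ defined by $\varphi_v$ and $c$.

Let $B$ be an exceptional divisor. At least two coordinates are nodes on $B$. So $\pr_{12}(B)$ lies over a node of $X_v$ or of $Y_w$. Hence $D_{12}$ is numerically trivial on $B$ unless $\pr_{12}(B)=C_{e,\tau e}$. In that case $z\cdot B$ is a multiple of the degree of $u$ on a general fibre of $B\to C_{e,\tau e}$. A general point of $C_{e,\tau e}$ is the reduction of a pair lying over some $(t,\tau t)$. The multidegree of $u$ over it is $\Delta(\tau t)-D(t)=0$. So $z\cdot B=0$.

The conditions just used are equations with rational coefficients in $D$, $\varphi_v$ and $c$. They therefore hold for the conjugates, and the same argument applies to $\bar z$.

Finally, pass to a smooth projective toroidal resolution of $\cW$. By Proposition~\ref{open}, $z$ vanishes over $S^\circ$. By weights, it is then a sum of Gysin images from the components of the remaining fibres. The class $\bar z$ restricts to zero on each of them, so $z\cdot\bar z=0$.
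\QED

\section{The Hodge index theorem and reconstruction}\label{index}

\subsection{}\label{nefsection}
We keep the setting of Section~\ref{setting} and assume that $Y$ is not isotrivial. Let $F$ denote the class of a fibre over $S$. Define real divisor classes on $\cX$ and on $\cZ$ by
\[
\Omega=-\pr_{1*}(D\cdot\bar D),\qquad L=\omega_Y+D+\bar D+\Omega.
\]
Then $L=-\pr_{12*}(u\cdot\bar u)$. Indeed, this can be checked away from codimension two in $\cZ$. There $\cW$ is a base change of $\cY$ and $\Delta_{23}$ is a section through the smooth locus, so the formula follows from adjunction. Proposition~\ref{null} therefore gives
\begin{equation}\label{zero}
L\cdot D\cdot\bar D=0,\qquad L\cdot D\cdot F=0.
\end{equation}

Let $(x,y)$ be a point of $X\times Y$ over the function field of a finite cover $S'\to S$. After enlarging $S'$, the minimal regular model $\cY'$ of $Y$ over $S'$ maps to the slice of $\cZ$ at $x$. Let $D_x$ be the pullback of $D$ to $\cY'$. The projection formula and adjunction give
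\begin{equation}\label{height}
\Omega\cdot x=-D_x\cdot\bar D_x,\qquad
L\cdot(x,y)=-(y-D_x)\cdot(y-\bar D_x).
\end{equation}

\begin{Lemma}\label{nef}
The class $L$ is nef. It has positive degree on $\{x\}\times Y$ and on $X\times\{y\}$. The class $\Omega$ is non-negative on vertical curves, and $\Omega\cdot F>0$.
\end{Lemma}

\Proof
The class $y-D_x$ has degree zero on the fibres of $\cY'$. By \eqref{height} and the Hodge index theorem, $L$ is non-negative on horizontal curves.

By \eqref{restriction} and \eqref{Xi},
\[
\Omega\cdot X_v=-D_v\cdot\bar D_v+n_vc
=\tr(\bar\varphi_v^{\,\dagger}\varphi_v)-c-\bar c+n_vc.
\]
Positivity of the Rosati form and the Cauchy--Schwarz inequality give
\[
\tr(\bar\varphi_v^{\,\dagger}\varphi_v)\ge|\tr(\varphi_v^\dagger\varphi_v)|=2g_v|c|.
\]
Also $c>0$ if $n_v>0$. So $\Omega\cdot X_v\ge|c|(2g_v-2+n_v)$, which proves the assertions on $\Omega$. The two degrees of $L$ are $2g$ and $\tr(\bar\varphi^\dagger\varphi)$, and both are positive.

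On $Z_{vw}$ with $w\ne\tau v$, the class $L\equiv\omega_Y+\Omega$ is nef. For $w=\tau v$ we have
\[
L|_{Z_{vw}}\equiv L_v+\sum_e\bigl(X_v\times\{b_e\}-\Xi_e\bigr)+\sum_e\bigl(c\,\{a_e\}\times Y_w-\Xi_e\bigr),
\]
where
\[
L_v=K_{Y_w}+D_v+\bar D_v-(D_v\cdot\bar D_v)\,\{x\}\times Y_w.
\]
The class $L_v$ is the analogue of $L$ for the constant curves $X_v$ and $Y_w$. It is nef by the analogue of \eqref{height} on $T\times Y_w$, for any curve $T\to X_v\times Y_w$. The two sums are effective. They are supported on curves on which $D$ has degree zero, and $L$ has the degree of $\omega_Y+\Omega$ on such curves. Hence $L|_{Z_{vw}}$ is nef.
\QED

From now on we pull these classes back to a smooth projective toroidal resolution $\widetilde\cZ$ of $\cZ$.

\begin{Proposition}\label{big}
After adding a multiple of $F$ to $D$, we have $L\cdot D\cdot G=0$ for every divisor $G$ on $\widetilde\cZ$. Moreover $L^3>0$.
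\end{Proposition}

\Proof
By \eqref{zero} and Lemma~\ref{nef}, $L^2F=L(\omega_Y+\Omega)F>0$. Adding a multiple of $F$ to $D$ changes neither $L$ nor \eqref{zero}. So we may arrange that $L^2D=0$.

Since $L$ is nef, the form $(G,G')\mapsto LGG'$ has at most one positive eigenvalue. The class $L+F$ has positive square for this form, so the form is negative semidefinite on its orthogonal complement. The real and imaginary parts of $D$ lie in this complement, and their squares add up to $LD\bar D=0$. So both lie in the radical. This is the first assertion.

We next show that $\Omega$ is nef. Only horizontal curves $x$ remain to be checked. Take for $G$ the slice at $x$. On $\cY'$, the equality $L\cdot D_x=0$ together with \eqref{height} gives
\[
\omega_Y\cdot D_x+D_x^2=0.
\]
Write $D_x=R+iI$ with $R$ and $I$ real. Their degrees on the fibres are $1$ and $0$. So $I^2\le0$, and $\omega_YR+R^2=I^2\le0$. Put $m=2g-2$. The Hodge index theorem gives $(mR-\omega_Y)^2\le0$, so
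\[
m^2R^2\le2m\,\omega_YR-\omega_Y^2\le-2mR^2-\omega_Y^2.
\]
Thus $R^2<0$, and $\Omega\cdot x=-R^2-I^2>0$.

Finally, $L$, $\omega_Y$ and $\Omega$ are nef, and $L$ annihilates $D$ and $\bar D$. Hence
\[
L^3=L(\omega_Y+\Omega)^2\ge L\,\omega_Y^2=\tr(\bar\varphi^\dagger\varphi)\,(\omega_Y^2)_{\cY}>0
\]
by Szpiro's theorem.
\QED

\subsection{}\label{globalfield}
The following is Luo's form of the Hodge index theorem \cite{Lu}. We include the proof, since we need it for real classes and in characteristic $p$.

\begin{Lemma}\label{luo}
Let $L$ be a nef real divisor class on a smooth projective threefold, with $L^3>0$. Let $D$ be a real class with $LDG=0$ for all divisors $G$. Then $D$ is numerically a linear combination of prime divisors on which $L$ is numerically trivial.
\end{Lemma}

\Proof
Write $L\equiv H+\sum e_iG_i$ with $H$ ample, $G_i$ prime and $e_i>0$. Call $G_i$ \emph{contracted} if $L|_{G_i}\equiv0$.

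The form $(G,G')\mapsto HGG'$ on numerical classes is non-degenerate with exactly one positive eigenvalue, and $HL^2>0$. So it is negative definite on the orthogonal complement of $L$. This complement contains $D$ and the contracted $G_i$. After subtracting a combination of the latter from $D$, we may assume that $HDG_i=0$ for each contracted $G_i$. The hypothesis on $D$ is preserved.

On every $G_i$, the class $D$ is now orthogonal to a non-zero nef class, namely $H$ or $L$. So $D^2G_i\le0$ by the Hodge index theorem for surfaces. Hence $0=LD^2\le HD^2$, and negative definiteness gives $D\equiv0$.
\QED

\begin{Proposition}\label{onevariable}
There is an isomorphism $X_{\overline K}^{\perf}\simeq Y_{\overline K}^{\perf}$ inducing $\varphi$.
\end{Proposition}

\Proof
Apply Lemma~\ref{luo} to the real and imaginary parts of $D$. We get $D\equiv\sum d_iG_i$ with $L|_{G_i}\equiv0$. Let $C\subset(X\times Y)_{\overline K}$ be the reduced union of the generic fibres of the $G_i$. It is not empty, since $D$ has degree $1$ on $\{x\}\times Y$. By Lemma~\ref{nef}, each of its components dominates both factors.

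If $(x,y)\in C(\overline K)$, then $L\cdot(x,y)=0$. By \eqref{height} and the equality case of the Hodge index theorem, $y-D_x$ is numerically a multiple of $F$ on $\cY'$. If $(x,y')$ is also a point of $C$, it follows that $(y-y')^2=0$.

On the other hand, every section of $\cY'$ has negative square. Indeed, $(my-\omega_Y)^2\le0$ and adjunction give $(m^2+2m)y^2\le-\omega_Y^2<0$, where $m=2g-2$. So $(y-y')^2<0$ unless $y=y'$.

Thus $C(\overline K)\to X(\overline K)$ is injective. So $C$ is irreducible, and its normalization is purely inseparable over $X$ and has genus $g$. By the Riemann--Hurwitz formula it is purely inseparable over $Y$ as well. Therefore $C$ is the graph of an isomorphism of perfections. On the generic fibre, $D$ is numerically the multiple of $C$ which has degree $1$ over $X$. Hence this isomorphism induces $\varphi$.
\QED

\subsection{}
{\it Proof of Theorem~\ref{main}.}
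An isomorphism of perfections over $\overline K$ is determined by its action on $V$. Indeed, an automorphism acting trivially has multiplier $1$. So it is an automorphism of the curve, and it is trivial because $g\ge2$. This proves injectivity. It also shows that an isomorphism over $\overline K$ whose action on $V$ is $G_K$-equivariant descends to $K^{\perf}$.

An equivariant outer isomorphism $\phi$ is also determined by its action $\varphi$ on $V$. For the kernel of $\Out(\pp_X^{[n]})\to\mathrm{GL}(V)$ has a filtration whose graded pieces have negative Frobenius weights, and so it has no non-trivial invariant element. It therefore suffices to realize $\varphi$ over $\overline K$.

Replacing $\phi$ by its inverse if necessary, assume that $Y$ is not isotrivial. Extend $X$ and $Y$ to smooth families over a smooth variety $B$ over a finite field, with function field $K$. The outer actions factor through $\pi_1(B)$. So $\phi$ specializes to the function field of every curve in $B$.

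The curves in $B$ along which $Y$ is not isotrivial are Zariski dense, and Proposition~\ref{onevariable} applies to each of them. In particular, $c$ is a power of $p$. After replacing $X$ or $Y$ by a Frobenius twist, we may assume that $c=1$. The isomorphisms of perfections are then isomorphisms of curves.

The scheme $\Isom_B(X,Y)$ is finite over $B$, and the locus in it where the induced map of Tate modules equals $\varphi$ is open and closed. The image of this locus in $B$ is dense. Hence the locus has a point over $\overline K$.
\QED

\section{Cohomological motivic algebras}\label{algebras}

\subsection{}
Recall from \cite[Section 3]{I} that $M_X=f_*\uni_X$, where $f:X\to\Spec k$ is the structure morphism. Its underlying motive is the dual of $M(X)$. A rational point gives an augmentation $M_X\to\uni$. Let $\mathsf{R}_\ell$ be the $\ell$-adic realization.

\begin{Lemma}\label{bar}
Let $k$ be algebraically closed of characteristic $p$, and let $a:M_Y\to M_X$ be an equivalence between the algebras of two smooth curves. For every $n$ there are a finitely generated subfield $K\subset k$, over which the curves are defined, and a $G_K$-equivariant outer isomorphism $\pp_X^{[n]}\to\pp_Y^{[n]}$ whose abelianization is dual to $H^1(a)$.
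\end{Lemma}

\Proof
Let $\mathcal{T}$ be the filtered colimit, over the finitely generated subfields $K\subset k$, of the categories of finite dimensional continuous $\QQ_\ell$-representations of $G_K$. Compact motives and their morphisms descend to such subfields \cite{CD}. So $H^0\mathsf{R}_\ell$ lifts to a lax monoidal functor $\DM(k)\to\operatorname{Ind}(\mathcal{T})$.

For two augmentations $\epsilon$ and $\epsilon'$ of $M_Y$, put
\[
P(\epsilon,\epsilon')=\Spec H^0\mathsf{R}_\ell(\uni\otimes_{\epsilon,M_Y,\epsilon'}\uni).
\]
These bar constructions form a transitive pro-unipotent groupoid in $\mathcal{T}$. On augmentations given by points, it is the unipotent \'etale fundamental groupoid with its Galois action. This is Beilinson's description by the cosimplicial path space; see \cite[Section 3]{DG} and \cite[Appendix]{I}.

Choose points $x\in X$ and $y\in Y$, and put $\epsilon=x^*\circ a$. Then $a$ identifies the unipotent fundamental group of $(X,x)$ with $P(\epsilon,\epsilon)$. The bitorsor $P(\epsilon,y^*)$ identifies the latter with the group of $(Y,y)$, up to inner automorphisms. The $n$-step quotients of these objects are of finite type, so they are defined over a single $K$.
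\QED

{\it Proof of Theorem~\ref{motivic}.}
We first prove (1). Lemma~\ref{bar} and Theorem~\ref{main} give an isomorphism of perfections over $\overline k$ with the prescribed action on $H^1$. It is unique, so it descends to $k$. Conversely, relative Frobenius is a universal homeomorphism, and so it induces an equivalence of motives with rational coefficients \cite{CD}.

Next we prove (2). Let $k=\FF_q$. Write $h^0\oplus h^1\oplus h^2$ for the Chow--K\"unneth decomposition of the motive underlying $M_X$ or $M_Y$. The $q$-Frobenius commutes with all morphisms between shifts of tensor products of these motives. On $h^{i_1}\otimes\dots\otimes h^{i_r}$ it is annihilated by a polynomial whose roots have weight $\sum i_a$. Hence
\[
\Hom(h^{i_1}\otimes\dots\otimes h^{i_r},h^i[j])=0\qquad\text{unless }i=\textstyle\sum i_a.
\]
If $i=\sum i_a$, this group is a direct summand of the motivic cohomology group $H^{2+j}(Z,\QQ(1))$, where $Z$ is a product of two projective curves. It vanishes for $j<0$, because $\FF_q^\times$ is torsion.

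So all the spaces of multilinear maps among $M_X$ and $M_Y$ are discrete. Morphisms of commutative algebras between them can therefore be computed in the homotopy category. An isomorphism there is graded. It consists of a quasi-isogeny $\varphi$, acting on $h^1$, and a scalar $c\in\QQ^\times$, acting on $h^2$. Compatibility with the product says exactly that $\varphi^\dagger\varphi=c$.
\QED

\subsection{}
We end with the question of formality.

\begin{Corollary}\label{nonformal}
Let $X$ be a non-isotrivial smooth projective curve of genus at least $2$ over a perfect field $k$ of characteristic $p$. Let $C$ be the complement of a rational point. Then $M_C$ is not a trivial square zero extension of $\uni$ in $\CAlg(\DM(k))$.
\end{Corollary}

\Proof
Suppose that it is. We may assume that $k$ is algebraically closed. Multiplication by $2$ on the augmentation ideal is then an automorphism of the algebra $M_C$. Take $n=n(g)$. By Lemma~\ref{bar}, for some finitely generated $K$ there is a $G_K$-equivariant outer automorphism of $\pp_C^{[n]}$ acting by $2$ on $V=V_C=V_X$.

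Let $G$ be the Zariski closure of the image of $G_K$ in $\Out(\pp_C^{[n]})$. The above automorphism commutes with $G$, and it acts by positive powers of $2$ on the graded pieces of the kernel of $\Out(\pp_C^{[n]})\to\mathrm{GL}(V)$. So $G$ embeds in $\mathrm{GL}(V)$.

Since $V$ is pure of non-zero weight, $G$ contains the homotheties, and they are central in $G$. The group $G$ also acts by outer automorphisms on the quotient $\pp_X^{[n]}$. We obtain equivariant outer automorphisms of $\pp_X^{[n]}$ with multiplier $\lambda^2$ for every $\lambda\in\QQ_\ell^\times$. This contradicts Theorem~\ref{main}, by which every multiplier is a power of $p$.
\QED

\end{document}
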